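# Large admissible representations of GL₂(F)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd and let $F\ne\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We construct an absolutely irreducible admissible unitary Banach representation of $\mathrm{PGL}_2(F)$ of Gelfand–Kirillov dimension $3[F:\mathbb Q_p]$, the largest possible. It has no infinitesimal character, and its reduction has infinite length. In characteristic $p$ we construct a cyclic admissible representation of infinite length, and an irreducible admissible representation of dimension greater than $[F:\mathbb Q_p]$.

## 1. Introduction

Throughout, $p$ is odd, $d=[F:\mathbb Q_p]\ge2$ and $G=\mathrm{PGL}_2(F)$. The Gelfand–Kirillov dimension $\mathrm{GK}$ of an admissible representation of $G$ is at most $3d$. Principal series have dimension $d$.

### Known results

For $\mathrm{GL}_2(\mathbb Q_p)$, irreducible admissible mod $p$ representations are finitely presented and have dimension at most one. Finitely generated admissible representations have finite length [Em, §2.3]. Absolutely irreducible admissible unitary Banach representations are residually of finite length and have an infinitesimal character [CDP, Do].

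For $F\neq\mathbb Q_p$, Schraen [Sc] (for $d=2$) and Wu [Wu] showed that supersingular representations are not finitely presented. There are also non-admissible irreducible representations; see [LS]. But the known results on the size of admissible representations agree with the case of $\mathbb Q_p$.

* Breuil, Herzig, Hu, Morra and Schraen proved that generic Hecke eigenspaces in mod $p$ cohomology have dimension $d$ and finite length, for $F$ unramified [B1, B2, B3].
* An admissible Banach representation with an infinitesimal character has dimension less than $2d$ (Dospinescu–Paškūnas–Schraen [DPS1]), and in fact at most $d$ (Sorgdrager [So1]).
* An infinite-dimensional admissible mod $p$ representation of $G$ satisfying a Casimir annihilation condition has dimension $d$ (Sorgdrager, Zhao [So2, Zh]) and finite length (Dotto–Le–Le Hung–Morra [DLLM]). This covers non-Eisenstein Hecke eigenspaces for every $F$.

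Each of these results assumes a global origin or a condition on the Casimir operators. To my knowledge it has been open whether irreducibility or finite generation can replace these assumptions. For infinitesimal characters the question is discussed in [DS] and [DPS2, §1.2], and for finite length in [Em, §2.3]. We show that they cannot.

### New results

**Theorem A.** *Over some finite extension of $\mathbb Q_p$ there is an absolutely topologically irreducible admissible unitary Banach representation $\Pi$ of $G$ with $\mathrm{GK}(\Pi)=3d$. Its locally analytic vectors have no infinitesimal character, and its reduction has infinite length.*

**Theorem B.** *Over some finite field of characteristic $p$ there is an admissible smooth representation of $G$ which is generated by one vector and has infinite length. It has dimension $3d$, and it has a subrepresentation that is not finitely generated.*

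**Theorem C.** *There is an irreducible admissible supersingular representation $\pi$ of $G$ over $\overline{\mathbb F}_p$ with $\mathrm{GK}(\pi)>d$.*

In particular, this $\pi$ is not a subquotient of any of the Hecke eigenspaces above. I do not know whether it can be chosen of dimension $3d$.

There are two main ingredients. The first is a quantitative form of the Schraen–Wu theorem (Theorem 4.1). The second concerns $H=\ker(\mathrm{SL}_2(\mathcal O_F)\to \mathrm{SL}_2(\mathcal O_F/p))$.

**Theorem D.** *Let $k$ be a field of characteristic $p$, let $0\ne\lambda\in k[[H]]$, and let $\eta>0$. There is a constant $C$ such that every finite-dimensional smooth $k$-representation $V$ of $H$ satisfies*
$$\dim\ker(\lambda|V)\le \eta\dim V+C\dim V_H .$$

Applied to the finite-dimensional quotients of $k[[H]]/J$, this shows that every nonzero two-sided ideal $J$ has finite codimension. That answers, for these groups, a question of Ardakov and Brown [AB]. The case of $\mathrm{SL}_2(\mathbb Z_p)$ is due to Ardakov, Wei and Zhang [AWZ].

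We deform representations by regluing them along the amalgam decomposition of $G$, following Paškūnas and Breuil–Paškūnas [Pa1, Pa2, BP]. The two ingredients show that small subrepresentations do not survive a general deformation. The proofs of Theorems C and D are local. Theorems A and B also use the recent results [So2, Zh, DLLM], only through Fact 2.3.

## 2. Notation and quoted results

Let $\mathcal O,\varpi,q,e$ be the ring of integers, a uniformizer, the residue cardinality and the ramification index of $F$. Let $K=\mathrm{PGL}_2(\mathcal O)$, with congruence subgroups $K_n$ of level $\varpi^n$. Let $I$ be the upper Iwahori subgroup and $I_1$ its pro-$p$ radical. Put
$$w=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\qquad \alpha=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\qquad N=I\rtimes\langle w\rangle .$$
Then $G=K*_IN$. Let $\mathsf U^{\pm}$ be the upper and lower unipotent subgroups of $K$.

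As $p$ is odd, $H\cong K_e$. This group is uniform of dimension $3d$, and $H^{p^n}=K_{e(n+1)}$. Put $\mathfrak g=\mathfrak{sl}_2(\mathcal O)$ and $\Lambda=k[[H]]$, with maximal ideal $\mathfrak m$. Then $\operatorname{gr}\Lambda=k\otimes\operatorname{Sym}_{\mathbb F_p}(\mathfrak g/p)$, where $x\in\mathfrak g$ corresponds to the class of $\exp(px)-1$.

For an admissible $\pi$, the dual $\pi^\vee$ is finitely generated over $\Lambda$, and $\mathrm{GK}(\pi)$ is the dimension of the support of $\operatorname{gr}\pi^\vee$. Thus $\dim\pi^{K_n}\asymp q^{n\,\mathrm{GK}(\pi)/d}$. Call $\pi$ *torsion* if $\pi^\vee$ is $\Lambda$-torsion, that is, if $\mathrm{GK}(\pi)<3d$. For $\Gamma\in\{K,I,N\}$ put
$$\operatorname{rk}_\Gamma\pi=\operatorname{rank}_\Lambda(\pi^\vee)/[\Gamma:H].$$
For representations of $G$ we have $\operatorname{rk}_I=(q+1)\operatorname{rk}_K=2\operatorname{rk}_N$. The dimension and rank of an admissible unitary Banach representation are those of its reduction.

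A *$K$-injective representation* means an admissible representation of $G$ whose restriction to $K$ is injective. Its dual is $\Lambda$-free, so all its nonzero quotients have positive rank.

Let $\Omega$ be a representation of $G$ and $g\in\operatorname{Aut}_I(\Omega)$. The *twist* $\Omega_g$ is the representation with the same action of $K$, and with the action of $N$ conjugated by $g$.

**Fact 2.1** (Wu). *Let $\pi$ be irreducible supersingular over an algebraically closed field. For a suitable irreducible $K$-subrepresentation $\sigma\subset\pi$, the space $\sum_{i\ge0}k[\mathsf U^+]\alpha^i\sigma$ is not admissible as a representation of $\mathsf U^+$.*

This is what the proof of the main theorem of [Wu] (Theorem 3.8) establishes. Finite presentation of $\pi$ is used there only to deduce that this space is admissible.

**Fact 2.2.** *There is a nonzero $K$-injective $\Omega$ over $\overline{\mathbb F}_p$ such that the Hecke operator $T$ is nilpotent on $\operatorname{Hom}_K(\sigma,\Omega)$ for every irreducible $\sigma$.*

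Indeed, take an admissible supersingular representation of $G$ [Pa1]. Embed it in an injective representation with the same socle by [BP, Corollary 9.11], and take invariants under the centre of $\mathrm{GL}_2(F)$.

**Fact 2.3.** *There are a finite field $k$, a nonzero $K$-injective $\Omega$ over $k$, and a commutative complete noetherian local $k$-algebra $(S,\mathfrak m_S)$ with residue field $k$, acting $G$-linearly on $\Omega$, such that:*

1. *$\Omega=\bigcup_n\Omega[\mathfrak m_S^n]$;*
2. *$\Omega[\mathfrak m_S]$ has finite length and dimension at most $d$;*
3. *every irreducible subrepresentation of $\Omega\otimes\bar k$ is supersingular.*

Here is how to extract this from the literature. Choose a totally real field $\mathbf F$ with $\mathbf F\otimes\mathbb Q_p=F$, an auxiliary place $v'\nmid 2p$, and a CM quadratic extension of $\mathbf F$ in which $v'$ and the place above $p$ are inert. Induce a mod $p$ character with prescribed components at these two places. This gives a representation $\bar r$ which is absolutely irreducible at both places and has cyclotomic determinant at $p$. It comes from a CM form of parallel weight two. That form transfers to the totally definite quaternion algebra split at all finite places except possibly $v'$.

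Let $\Omega$ be the mod $p$ completed cohomology of this algebra, with sufficiently small tame level and fixed central character, localized at $\bar r$. The central character is trivial at $p$, and $\Omega$ is $K$-injective. Let $S$ be the Hecke algebra, which is a quotient of the deformation ring of $\bar r$. Property (3) holds because a nonzero eigenvalue of $T$ would make $\bar r$ nearly ordinary, hence reducible, at $p$.

Property (2) is the substantial input. Since $\bar r$ is absolutely irreducible, $\Omega[\mathfrak m_S]$ satisfies the Casimir condition [So2, proof of Theorem 5.3.1]. It therefore has dimension at most $d$ [Zh, Theorem 1.1] and finite length [DLLM, §1].

## 3. Proof of Theorem D

Fix $\lambda\neq0$ and write $z(V)=\dim\ker(\lambda|V)$. This is additive on direct sums and subadditive on exact sequences. For an open subgroup $H'\subset H$ put
$$\kappa(H')=z(k[H/H'])/[H:H'].$$
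Since $H'$ is pro-$p$, every finite-dimensional $X$ induced from $H'$ satisfies $z(X)\le\kappa(H')\dim X$.

A fixed nonzero polynomial has kernel of dimension $O(p^{m(n-1)})$ on $k[x_1,\dots,x_n]/(x_i^{p^m})$. Applying this to the symbol of $\lambda$ gives
$$\kappa(H^{p^m})\longrightarrow0. \tag{3.1}$$

Our plan is to find, in a bounded power of $V$, a subquotient of positive proportion that is induced from a small subgroup, and then to iterate. The use of Frobenius powers is inspired by [AWZ, Ar].

**Lemma 3.1.** *Let $M$ be a finite-dimensional $k[X_1,\dots,X_s]$-module generated by $\mu$ elements. For every $m\ge1$, each subquotient of $M$ is generated by at most $m^s\mu+(s/m)\dim M$ elements.*

*Proof.* It suffices to treat submodules. Write $M=k[X]^\mu/R$, let the submodule be $R'/R$, and fix a monomial order. Then $R'/R$ is generated by those elements of a minimal Gröbner basis of $R'$ whose leading monomials are standard for $R$. These monomials form an antichain for divisibility.

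At most $m^s\mu$ of them have all exponents less than $m$. If the $i$-th exponent of one is at least $m$, then the line through it in direction $i$ contains at least $m$ standard monomials and no other member of the antichain. There are $\dim M$ standard monomials in all. ∎

### Peak systems

Let $\mathcal L$ be a finite free $\mathbb Z_p$-module with a continuous linear action of $H$. Put $A=\mathbb F_p[[\mathcal L]]$, with maximal ideal $\mathfrak n$. Let $\mathcal F$ be the $A$-algebra of functions $H\to A$ of the form
$$\varphi(h)=\sum_{i=1}^t u_i\,h(a_i),\qquad u_i,a_i\in A .$$
It is stable under right translation.

A *peak system* consists of a proper open $H$-stable ideal $\mathfrak e\subset A$, functions $\psi_1,\dots,\psi_s\in\mathcal F$, and open subgroups $H_1,\dots,H_s$, such that
$$\psi_j(H)\subset\mathfrak e,\qquad \psi_j(H\smallsetminus H_j)\subset\mathfrak n\mathfrak e .$$
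Put $\delta_j=\psi_j(1)$.

A *filtered module* is a finite-dimensional smooth $k$-representation $V$ of $\mathcal L\rtimes H$, with a finite, exhaustive and separated decreasing filtration by subrepresentations $F^n$, such that $\mathfrak eF^n\subset F^{n+1}$. The $\delta_j$ act on $\operatorname{gr}V$ in degree one. Put
$$\mu(V)=\dim\Big(\operatorname{gr}V\Big/\sum_j\delta_j\operatorname{gr}V\Big).$$

**Proposition 3.2.** *Fix a peak system and let $\kappa=\max_j\kappa(H_j)$. For every $c>\kappa$ there is $C$ such that $z(V)\le c\dim V+C\mu(V)$ for all filtered modules $V$.*

*Proof.* Call $c$ *attainable* if such a $C$ exists. Every $c\geq 1$ is attainable. Write each $\psi_j$ as a sum of $t$ terms as above. It suffices to show that if $c>\kappa$ is attainable, with constant $C$, then so is every number greater than $c-(c-\kappa)/(st)$.

Fix $m,r\ge1$, and a power $P$ of $p$ with $\mathfrak n^P\subset\mathfrak e^r$. Let $V$ be a filtered module. Since $\sum_j\delta_j^P\operatorname{gr}V$ has codimension at most $P^s\mu(V)$, some $j$ satisfies
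$$\operatorname{rank}(\delta_j^P|\operatorname{gr}V)\ge(\dim V-P^s\mu(V))/s. \tag{3.2}$$
Put $\varphi=\psi_j^P$. Its values lie in $\mathfrak e^P$, and in $\mathfrak e^{P+r}$ outside $H_j$. Since we are in characteristic $p$, we can write $\varphi(h)=\sum_{i=1}^tu_ih(a_i)$ with the *same* number $t$ of terms.

Let $H$ act on $C^\infty(H,V)$ by $(gf)(h)=g\,f(g^{-1}h)$, and let $\mathcal L$ act on values. Put $W=V^t$. The map
$$\Phi:W\to C^\infty(H,V),\qquad \Phi(v_1,\dots,v_t)(h)=\sum_ih(a_i)v_i$$
is $\mathcal L\rtimes H$-equivariant. For $u=(u_i)\in A^t$, $g\in H$ and $v\in V$, we have
$$\Phi(g(u)v)(h)=g\big(\varphi(g^{-1}h)\big)\,v. \tag{3.3}$$

Let $\mathcal U\subset A^t$ be the $A$-span of $Hu$. It has $b$ generators, with $b$ independent of $V$. Make $W$ a filtered module by
$$\mathbf F^n=(F^n)^t+\mathcal U F^{n-P}.$$
Then $\operatorname{gr}W$ is a quotient of $t+b$ shifted copies of $\operatorname{gr}V$, so $\mu(W)\le(t+b)\mu(V)$. By (3.3), $\Phi(\mathbf F^n)\subset C^\infty(H,F^n)$.

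For a residue class $n_0$ modulo $r$, consider the filtered module
$$W'=\bigoplus_{n\equiv n_0}\mathbf F^n/\mathbf F^{n+r}.$$
We have $t\,z(V)\le z(W')$ and $\mu(W')\le\mu(W)+\sum_{n\equiv n_0}\dim\operatorname{gr}^nW$. By averaging, choose $n_0$ so that
$$\mu(W')\le(t+b)\mu(V)+(t/r)\dim V. \tag{3.4}$$

The map $\Phi$ induces
$$\Phi':W'\to C^\infty\Big(H,\bigoplus_{n\equiv n_0}F^n/F^{n+r}\Big).$$
Let $X_0$ be the space of functions in its image that are supported on $H_j$. Then $X=\bigoplus_{g\in H/H_j}gX_0$ is an $\mathcal L\rtimes H$-subrepresentation of the image. As a representation of $H$ it is induced from $H_j$, so $z(X)\le\kappa\dim X$.

For $n\equiv n_0$ and $v\in F^{n-P}$, the function $\Phi'(uv)$ lies in $X_0$, and its value at $1$ is $\delta_j^Pv\bmod F^{n+r}$. Hence $\dim X$ is at least the rank in (3.2).

Give $W_1=\ker\Phi'$ and $W_2=W'/\Phi'^{-1}(X)$ the filtrations induced from $W'$. Their graded modules are subquotients of $\operatorname{gr}W'$. By Lemma 3.1,
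$$\mu(W_i)\le m^s\mu(W')+(st/m)\dim V.$$
Now use $z(W')\le z(W_1)+z(X)+z(W_2)$, and apply the attainability of $c$ to $W_1$ and $W_2$. Together with (3.2) and (3.4), this gives
$$z(V)\le\Big(c-\frac{c-\kappa}{st}+2C\Big(\frac{m^s}{r}+\frac sm\Big)\Big)\dim V+C'\mu(V),$$
with $C'$ independent of $V$. Choose first $m$ and then $r$ large. ∎

### Construction of peak systems

Let $\chi$ be a homomorphism from $A$ to a rank-one valuation ring, with $0<\max|\chi(\mathfrak n)|<1$. Put $Z_\chi=\{h\in H:\chi\circ h=\chi\}$.

**Lemma 3.3.** *Let $H'\supset Z_\chi$ be an open subgroup and let $0<\epsilon<1$. There are $\varphi\in\mathcal F$ and $\rho>0$ with $|\chi\varphi|=\rho$ on $H'$ and $|\chi\varphi|<\epsilon\rho$ outside $H'$.*

*Proof.* The span over $\operatorname{Frac}\chi(A)$ of the functions $h\mapsto\chi(h(a))$ is a unital algebra of continuous functions that separates the points of $Z_\chi\backslash H$. By Kaplansky's nonarchimedean Stone–Weierstrass theorem [Ka], such an algebra is uniformly dense. Approximate the indicator function of $H'$ within $\epsilon$, and clear denominators. ∎

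The next lemma is related to Marshall's bounds on coinvariants for $\mathrm{SL}_2(\mathbb Z_p)$ [Ma].

**Lemma 3.4.** *Let $Z$ be the centralizer in $H$ of a nonzero $l\in\mathfrak{sl}_2(F)$. Then $Z$ lies in open subgroups $H'$ with $\kappa(H')$ arbitrarily small.*

*Proof.* Let $\mathcal L$ be $\mathfrak g$ or $\mathcal O^2$, and put $V_n=k[\mathcal L/p^n]$. We first show that $z(V_n)=o(\dim V_n)$.

Apply Lemma 3.3 to the $\mathfrak n$-adic valuation of $A$, for which $Z_\chi=1$, and to $H^{p^m}$. We obtain a peak system with one function, with $H_1=H^{p^m}$, with $\mathfrak e=\mathfrak n^a$ for some $a\geq1$, and with $\delta_1\notin\mathfrak n^{a+1}$. Give $V_n$ the $\mathfrak e$-adic filtration. The polynomial estimate preceding (3.1), applied to the symbol of $\delta_1$, gives $\mu(V_n)=o(\dim V_n)$. By Proposition 3.2, $\limsup z(V_n)/\dim V_n\le\kappa(H^{p^m})$. Now use (3.1).

If $l$ is semisimple, take $\mathcal L=\mathfrak g$ and let $x\in\mathcal L$ be a nonzero multiple of $l$. If $l$ is nilpotent, take $\mathcal L=\mathcal O^2$ and let $x$ be a primitive vector in $\ker l$. In both cases $Z$ fixes $x$, and $\mathcal O^\times Hx$ is open in $\mathcal L$.

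Let $H'_n\supset Z$ be the stabilizer of $x\bmod p^n$. The image of $\mathcal O^\times Hx$ spans a direct summand of $V_n|_H$ which is a sum of copies of $k[H/H'_n]$. Its proportion in $V_n$ is bounded below. Therefore $\kappa(H'_n)\to0$. ∎

**Lemma 3.5.** *Take $\mathcal L=\mathfrak g$. For every $\eta>0$ there is $C$ such that $z(V)\le\eta\dim V+C\dim(V/\mathfrak nV)$ for all finite-dimensional smooth representations $V$ of $\mathfrak g\rtimes H$.*

*Proof.* Let $R$ be a valuation ring of $\operatorname{Frac}A$ dominating $A$, and choose $x\in\mathfrak n$ with $\mathfrak nR=xR$. Localize $R$ at $\sqrt{xR}$ and divide by $\bigcap x^nR$. This gives a rank-one valuation ring and a homomorphism $\chi$ as above.

The character of $\mathfrak g$ defined by $\chi$ is nontrivial. Its kernel has infinite index, because a field of characteristic $p$ has no nontrivial $p$-power roots of unity. This kernel contains $(h-1)\mathfrak g$ for all $h\in Z_\chi$. So $\sum_{h\in Z_\chi}(h-1)\mathfrak{sl}_2(F)$ is a proper $F$-subspace, and by the trace form $Z_\chi$ fixes a nonzero vector. By Lemma 3.4 there is an open subgroup $H_R\supset Z_\chi$ with $\kappa(H_R)<\eta$.

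Take $\varphi,\rho$ from Lemma 3.3 for $H_R$ and $\epsilon=|\chi(x)|$. Choose $n$ with $\epsilon^n<\epsilon\rho$. Let $\mathfrak e_R$ be the ideal generated by
$$\mathfrak n^n,\qquad \varphi(H\smallsetminus H_R),\qquad x\varphi(H_R).$$
Comparing absolute values shows that $\mathfrak e_RR$ is generated by $x\varphi(h_0)$ for some $h_0\in H_R$. Put $\psi_R(h)=x\varphi(hh_0)$. Then
$$\psi_R(H)\subset\mathfrak e_R,\qquad \psi_R(H\smallsetminus H_R)\subset\mathfrak n\mathfrak e_R,\qquad \mathfrak e_RR=\psi_R(1)R .$$

The condition $\mathfrak e_R\subset\psi_R(1)R'$ defines an open neighbourhood of $R$ in the Zariski–Riemann space of valuation rings $R'$ dominating $A$. This space is quasi-compact, so the neighbourhoods of finitely many $R_i$ cover it.

Let $\mathfrak e$ be the product over $i$ of all the $H$-conjugates of $\mathfrak e_{R_i}$. These are finite in number, since $\mathfrak e_{R_i}$ is open. Write $\mathfrak e=\mathfrak e_{R_i}\mathfrak f_i$. The products of $\psi_{R_i}$ with generators of $\mathfrak f_i$ form a peak system for $\mathfrak e$, with $\kappa<\eta$.

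Let $\mathfrak d$ be the ideal generated by their values at $1$. Then $\mathfrak dR'=\mathfrak eR'$ for every $R'$. By the valuative criterion for integral dependence, $\mathfrak e^{n+1}=\mathfrak d\mathfrak e^n$ for all $n$ at least some $n_1$. For the $\mathfrak e$-adic filtration on $V$ it follows that
$$\mu(V)\le\dim(V/\mathfrak e^{n_1+1}V)\le \dim_{\mathbb F_p}(A/\mathfrak e^{n_1+1})\cdot\dim(V/\mathfrak nV).$$
Apply Proposition 3.2. ∎

*Proof of Theorem D.* Fix $n$, and put $r=p^{2n}$ and $a=3dp^n$. For a class $i_0$ modulo $r$ let
$$V'=\bigoplus_{i\equiv i_0}\mathfrak m^iV/\mathfrak m^{i+r}V,\qquad\text{where }\mathfrak m^i=\Lambda\text{ for }i\le0 .$$
The group $H^{p^{2n}}$ acts trivially on $V'$. The $H$-equivariant isomorphism $\mathfrak g/p^n\cong H^{p^n}/H^{p^{2n}}$ therefore makes $V'$ a representation of $\mathfrak g\rtimes H$.

We have $\mathfrak nV'\supset\mathfrak m^aV'$, because $\mathfrak m^a$ vanishes in $k[H/H^{p^n}]$. By averaging, choose $i_0$ with
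$$\dim(V'/\mathfrak nV')\le\dim(V/\mathfrak m^aV)+\frac ar\dim V\le \dim(\Lambda/\mathfrak m^a)\dim V_H+3dp^{-n}\dim V .$$
Finally $z(V)\le z(V')$. Apply Lemma 3.5 with $\eta/2$, and then take $n$ large. ∎

**Corollary 3.6.** *Let $\Gamma\in\{K,I,N\}$, and let $\pi$ and $Q$ be admissible representations of $\Gamma$. As $V$ runs through finite-dimensional subrepresentations of $\pi$ with $\dim V\to\infty$,*
$$\dim\operatorname{Hom}_\Gamma(V,Q)\le(\operatorname{rk}_\Gamma Q+o(1))\dim V .$$
*Equality holds if $Q$ is injective.*

*Proof.* We have $\operatorname{Hom}_\Gamma(V,Q)=\operatorname{Hom}_{k[[\Gamma]]}(Q^\vee,V^\vee)$, and $\dim(V^\vee)_H\le\dim\pi^H$. If $M$ is a finitely generated torsion $\Lambda$-module, then $\dim\operatorname{Hom}_\Lambda(M,V^\vee)=o(\dim V)$. To see this, apply Theorem D to nonzero elements killing the generators of $M$.

Put $H_\Gamma=H$ for $\Gamma=K,I$. Put $H_N=H\cap wHw^{-1}=\exp(p\mathfrak i)$, where $\mathfrak i\subset\mathfrak g$ is the Iwahori Lie algebra. Then $H_\Gamma$ is uniform and normal in $\Gamma$. The group $\Gamma/H_\Gamma$ acts faithfully on $H_\Gamma/H_\Gamma^p$, as one sees by conjugating $\operatorname{diag}(1,-1)$ and then the upper nilpotent matrix.

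Let $\mathcal D$ be the skew field of fractions of $k[[H_\Gamma]]$. Its associated graded ring is commutative, so inner automorphisms act trivially on that ring. Hence $\Gamma/H_\Gamma$ acts on $\mathcal D$ by outer automorphisms. The localization $\mathcal D*(\Gamma/H_\Gamma)$ of $k[[\Gamma]]$ is therefore simple artinian.

Consequently, for $n=[\Gamma:H_\Gamma]$, the module $(Q^\vee)^n$ contains a free $k[[\Gamma]]$-module of rank $n\operatorname{rk}_\Gamma Q$ with torsion quotient. This proves the inequality. If $Q$ is injective, apply the inequality also to a complement of $Q$ in some $C^\infty(\Gamma,k)^r$. ∎

## 4. A quantitative Schraen–Wu theorem

For a subspace $U$ of a representation, write $KU$ for the span of its $K$-translates. If $U$ is $N$-stable, then $\dim KU-\frac{q+1}2\dim U$ is the Euler characteristic per vertex of the associated coefficient system on the tree. We show that it can be negative in proportion to $\dim U$.

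**Theorem 4.1.** *Let $k$ be algebraically closed, and let $\pi$ be irreducible admissible supersingular with $\mathrm{GK}(\pi)\le d$. There are $c>0$ and $N$-stable subspaces $U\subset\pi$ of arbitrarily large finite dimension such that*
$$\dim KU\le\Big(\frac{q+1}2-c\Big)\dim U .$$

*Proof.* Suppose not. Then, for $N$-stable $U$ with $\dim U\to\infty$,
$$\dim KU\ge\Big(\frac{q+1}2-o(1)\Big)\dim U. \tag{4.1}$$
Put $M=\pi^\vee$. We will contradict Fact 2.1.

**Step 1: the invariants are nearly a direct sum over branches of the tree.** Let $V\subset\pi$ be $K$-stable, of large finite dimension. Applying (4.1) to $V\cap wV$ and then to $V+wV$ gives
$$\dim(V\cap wV)\le\Big(\frac2{q+1}+o(1)\Big)\dim V,\qquad \dim K(V+wV)\ge(q-o(1))\dim V. \tag{4.2}$$
So $a_n=\dim\pi^{K_n}$ satisfies $a_{n+1}\ge(q-o(1))a_n$. Hence $\mathrm{GK}(\pi)=d$ and $a_n\asymp q^n$. From now on, let $n\to\infty$ along a sequence on which $a_n/q^n$ tends to its upper limit.

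Let $v_0$ be the vertex fixed by $K$. For $v=gv_0$ put $K_n(v)=gK_ng^{-1}$ and $V(v)=\pi^{K_n(v)}$. Let $V^{(j)}\subset\pi^{K_{n+j}}$ be the sum of the $V(v)$ with $\operatorname{dist}(v,v_0)\le j$. Then $V^{(j+1)}=K(V^{(j)}+wV^{(j)})$.

By (4.2) and the choice of sequence, for fixed $j$ both $\dim V^{(j)}$ and $a_{n+j}$ equal $(q^j+o(1))a_n$. The case $j=1$, together with (4.1), shows that for adjacent vertices
$$\dim(V(v)\cap V(v'))=\Big(\frac2{q+1}+o(1)\Big)a_n. \tag{4.3}$$

Fix a positive multiple $i$ of $e$. For each of the $(q+1)q^{i-1}$ vertices $b$ at distance $i$ from $v_0$, let $W_b$ be the sum of the $V(v)$ with $b\in[v_0,v]$ and $\operatorname{dist}(b,v)\le2i$. Adding one vertex at a time and using (4.3), we get
$$\dim W_b\le\Big(1+\frac{q-1}{q+1}(q+\dots+q^{2i})+o(1)\Big)a_n=\Big(\frac{1+q^{2i+1}}{q+1}+o(1)\Big)a_n .$$

Consider the sum map
$$\Sigma:W=\bigoplus_bW_b\to\pi^{K_{n+3i}}.$$
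Its source has dimension at most $(q^{3i}+q^{i-1}+o(1))a_n$, and $\operatorname{im}\Sigma+V^{(i-1)}=V^{(3i)}$. So, for $n$ large in terms of $i$,
$$\dim\ker\Sigma+\dim\operatorname{coker}\Sigma\le C_1q^{n+i}, \tag{4.4}$$
with $C_1$ independent of $i$ and $n$.

**Step 2: the support of $\operatorname{gr}M$.** Let $\mathfrak b$ run through the images in $\mathfrak g/p$ of the intersections of $\mathfrak g$ with Borel subalgebras of $\mathfrak{sl}_2(F)$. There are finitely many such images, say $m$. Each generates an ideal of $\operatorname{gr}\Lambda$, with zero locus $Z(\mathfrak b)$. We claim that
$$\operatorname{supp}\operatorname{gr}M\subset\bigcup_{\mathfrak b}Z(\mathfrak b). \tag{4.5}$$

The largest submodule of $M$ of dimension less than $d$ is $G$-stable, hence zero. The characteristic variety of such a pure module is equidimensional, by the Gabber–Kashiwara theorem; see [Bj]. So if (4.5) fails, there are a minimal prime $\mathfrak p$ of $\operatorname{gr}M$, of dimension $d$, and elements $x_{\mathfrak b}\in\mathfrak b\smallsetminus\mathfrak p$ for all $\mathfrak b$. Lift the $x_{\mathfrak b}$ to $\mathfrak g$.

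Let $L$ be the multiple of $e$ in $[n+2i,\,n+2i+e)$. Write $K_L=H^P$, so that $P^d=q^{L-e}$. Let $\mathfrak a$ be the augmentation ideal of $k[[K_L]]$, and put
$$\Theta=\prod_{\mathfrak b}\big(\exp(pPx_{\mathfrak b})-1\big)\in\mathfrak a^m .$$
Take $i$ with $p^{i/e-1}\ge m+1$, so that $\pi[\mathfrak a^{m+1}]\subset\pi^{K_{n+3i}}$. We estimate the rank of $\Theta$ on $\pi[\mathfrak a^{m+1}]$ in two ways.

Each $W_b$ is stable under $K_L$ and fixed by $K_{n+2i}(b)$. Let $B$ be the Borel subgroup fixing an end whose ray from $v_0$ passes through $b$. Then $B\cap K_L\subset K_L(b)$, so $B\cap K_L$ acts trivially on $W_b$. The factor of $\Theta$ corresponding to $B$ therefore acts on $W_b$ as $g-1$ for some $g\in K_L^p$, and $g-1\in\mathfrak a^p$. So $\Theta$ kills $W[\mathfrak a^{m+1}]$.

The ideal $\mathfrak a^{m+1}$ has at most $(3d)^{m+1}$ generators, and each maps $\Sigma^{-1}(\pi[\mathfrak a^{m+1}])$ into $\ker\Sigma$. By (4.4),
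$$\operatorname{rank}(\Theta\,|\,\pi[\mathfrak a^{m+1}])\le (3d)^{m+1}C_1q^{n+i}.$$

On the other hand, $\pi[\mathfrak a^{m+1}]$ contains $\pi[\mathfrak m^{(m+1)P}]$, whose dual is $M/\mathfrak m^{(m+1)P}M$. The symbol $\prod x_{\mathfrak b}^P$ of $\Theta$ has degree $mP$. It acts injectively on a fixed submodule of $\operatorname{gr}M$ isomorphic to a shift of $\operatorname{gr}\Lambda/\mathfrak p$. Considering the elements of degree less than $P$ in that submodule, we see that the rank is at least
$$c_1P^d\ge c_1q^{n+2i-e},$$
with $c_1>0$ independent of $i$ and $n$. For large $i$ the two bounds contradict each other. This proves (4.5).

**Step 3: splitting $M$.** For $\ell\in\mathbb P^1(\mathbb F_q)$, let $Z_\ell$ be the union of those $Z(\mathfrak b)$ for which $\mathfrak b\bmod\varpi$ stabilizes $\ell$. If $\mathfrak b$ and $\mathfrak b'$ differ modulo $\varpi$, then $\mathfrak b+\mathfrak b'=\mathfrak g/p$. So distinct $Z_\ell$ meet only at the origin.

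Choose $n_0\geq0$ such that the local cohomology groups $H^0$ and $H^1$ of $\operatorname{gr}M$ at the origin vanish in degrees at least $n_0$. We claim that
$$\mathfrak m^{n_0}M=\bigoplus_\ell M_\ell,\qquad \operatorname{supp}\operatorname{gr}M_\ell\subset Z_\ell, \tag{4.6}$$
as $\Lambda$-modules.

For $r\ge1$, the space $M_{[r]}=\bigoplus_{n\ge0}\mathfrak m^nM/\mathfrak m^{n+r}M$ is a graded module over $\Lambda_{[r]}=\bigoplus_{n\geq 0}\mathfrak m^n/\mathfrak m^{n+r}$. Let $h_1,\dots,h_{3d}$ generate $H$, and let $P\ge r$ be any power of $p$. The elements $y_j=h_j^P-1$, placed in degree $P$, are central in $\Lambda_{[r]}$, because $[y_j,\mathfrak m^n]\subset\mathfrak m^{pP+n-1}$.

As a $k[y_1,\dots,y_{3d}]$-module, $M_{[r]}$ has a filtration with quotients $\bigoplus_{n\ge0}\operatorname{gr}^{n+j}M$, for $0\le j<r$. So its local cohomology groups $H^0$ and $H^1$ also vanish in degrees at least $n_0$. In these degrees, $M_{[r]}$ therefore equals the module of sections of its sheaf on the punctured spectrum.

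That sheaf splits canonically according to the disjoint images of the $Z_\ell\smallsetminus\{0\}$. The splitting commutes with $\Lambda_{[r]}$, is independent of $P$, and is compatible with change of $r$. Taking the inverse limit over $r$ in degree $n_0$ gives (4.6).

**Step 4: conclusion.** Let $\infty$ be the line stabilized by the upper triangular matrices, and let $\mathfrak u^\pm\subset\mathfrak g/p$ be the upper and lower nilpotent subalgebras.

If $\mathfrak b$ lies over $\ell\ne\infty$, then $\mathfrak b+\mathfrak u^+=\mathfrak g/p$. So $\operatorname{gr}M_\ell$ is finite over $k\otimes\operatorname{Sym}\mathfrak u^+$, and $M_\ell$ is finite over $k[[\mathsf U^+\cap H]]$. Likewise $\operatorname{gr}M_\infty$ is finite over $k\otimes\operatorname{Sym}\mathfrak u^-$. Hence, for large $j$,
$$J:=\mathfrak m^jM_\infty\subset\mathfrak a^-M,$$
where $\mathfrak a^-$ is the augmentation ideal of $k[[\mathsf U^-\cap H]]$. The quotient $M/J$ is finite over $k[[\mathsf U^+\cap H]]$. So the annihilator $J^\perp\subset\pi$ is admissible for $\mathsf U^+\cap H$.

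Let $\sigma\subset\pi$ be any irreducible $K$-subrepresentation. For $i\ge0$, the space $\alpha^i\sigma$ is fixed by $\mathsf U^-\cap H$, so it lies in $J^\perp$. Thus $\sum_ik[\mathsf U^+]\alpha^i\sigma$ lies in a finite sum of $\mathsf U^+$-translates of $J^\perp$, and is admissible. This contradicts Fact 2.1. ∎

## 5. An obstruction, and the proof of Theorem C

For a representation $\pi$ and a $G$-map $f:\Omega\to Q$, put
$$\mathcal E(\pi,f)=\{\varepsilon\in\operatorname{Hom}_I(\pi,\Omega):\ f\varepsilon\in\operatorname{Hom}_K(\pi,Q)+\operatorname{Hom}_N(\pi,Q)\}.$$

**Proposition 5.1.** *Let $\pi$ be admissible over $k$. Suppose that $\pi\otimes\bar k$ has an irreducible supersingular subrepresentation with $\mathrm{GK}\le d$. Let $\Omega$ be $K$-injective, and let $f:\Omega\to Q$ be a surjective $G$-map with $Q\ne0$. Then the image of $\mathcal E(\pi,f)$ in $\operatorname{Hom}_I(\pi^{K_n},\Omega)$ has unbounded codimension as $n\to\infty$.*

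*Proof.* Extending scalars cannot increase these codimensions, so assume $k=\bar k$. Put $\rho=\operatorname{rk}_KQ>0$. Take $U$ as in Theorem 4.1, and $n$ with $U\subset\pi^{K_n}$.

By injectivity, $\operatorname{Hom}_I(\pi^{K_n},\Omega)$ surjects onto $f\circ\operatorname{Hom}_I(U,\Omega)$. By Corollary 3.6, applied to $\Omega$ and to $\ker f$, this last space has dimension at least
$$\big((q+1)\rho-o(1)\big)\dim U .$$
The image of $\mathcal E(\pi,f)$ in it has dimension at most
$$\dim\operatorname{Hom}_K(KU,Q)+\dim\operatorname{Hom}_N(U,Q)\le\Big(\rho\Big(\frac{q+1}2-c\Big)+\rho\,\frac{q+1}2+o(1)\Big)\dim U .$$
The codimension is therefore at least $(c\rho-o(1))\dim U$. ∎

Let $k=\overline{\mathbb F}_p$, and let $\Omega$ be as in Fact 2.2. Let $\mathfrak J_n\subset\operatorname{End}_I(\Omega)$ be the ideal of endomorphisms killing $\Omega^{K_n}$. The ideal $\mathfrak J_1$ lowers the $K_1$-socle filtration, so it acts nilpotently on each $\Omega^{K_n}$. Thus $\mathcal X=1+\mathfrak J_1$ is a group. It is a complete metric space with basic open sets $g+\mathfrak J_n$.

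The operator $T$ on $\operatorname{Hom}_K(\sigma,\Omega)$ depends only on the action of $K$ and on the action of $w$ on $\Omega^{I_1}$. So it is unchanged by twisting by $g\in\mathcal X$. Every irreducible subrepresentation of $\Omega_g$ is therefore supersingular. The same holds for twists defined over any algebraically closed extension of $k$.

Every nonzero admissible representation has an irreducible subrepresentation. So Theorem C follows from the next result.

**Theorem 5.2.** *For all $g$ in a dense $G_\delta$ subset of $\mathcal X$, every nonzero subrepresentation of $\Omega_g$ has $\mathrm{GK}>d$.*

*Proof.* Write $\langle v\rangle_g$ for the subrepresentation of $\Omega_g$ generated by $v$. For $0\ne v\in\Omega$ and $C\in\mathbb N$, put
$$\mathcal X_{v,C}=\{g:\ \dim\langle v\rangle_g^{K_n}>Cq^n\text{ for some }n\}.$$
This set is open, because each translate of $v$ in $\Omega_g$ is a locally constant function of $g$. There are countably many pairs $(v,C)$. By Baire's theorem it suffices to show that $\mathcal X_{v,C}$ meets every $g_0+\mathfrak J_m$.

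Choose $\varepsilon_1,\varepsilon_2,\ldots\in\mathfrak J_m$ tending to zero, whose restrictions span $\operatorname{Hom}_I(\Omega^{K_n}/\Omega^{K_m},\Omega)$ for every $n\ge m$. This is possible by injectivity. Put
$$k'=k(t_1,t_2,\dots),\qquad \Omega'=\Omega\otimes k',\qquad g=g_0+\sum t_i\varepsilon_i,\qquad \pi=\langle v\rangle_g\subset\Omega'_g .$$

Suppose that $\mathrm{GK}(\pi)\le d$. Then the quotient map $f:\Omega'_g\to\Omega'_g/\pi$ is nonzero. The derivation $\partial_i=\partial/\partial t_i$ acts on $\Omega'$ and commutes with the untwisted action of $G$. Since $f$ kills $\pi$, the restrictions to $\pi$ of $f\partial_i$ and of $fg\partial_ig^{-1}$ are $k'$-linear. The first is $K$-equivariant. The second is equivariant for the twisted action of $N$. Moreover,
$$\partial_i-g\partial_ig^{-1}=\varepsilon_ig^{-1}.$$
Hence $\varepsilon_ig^{-1}|_\pi\in\mathcal E(\pi,f)$ for all $i$.

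The restrictions of these maps to $\pi^{K_n}$ span all $I$-maps to $\Omega'$ that vanish on $\pi^{K_m}$. That subspace has bounded codimension, which contradicts Proposition 5.1.

So $\mathrm{GK}(\pi)>d$, and $\dim\pi^{K_n}>Cq^n$ for some $n$. Write a basis of $\pi^{K_n}$ as linear combinations of translates of $v$, and clear denominators. Each translate is polynomial in finitely many $t_i$, because $g$ is locally unipotent. Specialize the $t_i$ in the infinite field $k$ so that these vectors remain independent. This gives an element of $\mathcal X_{v,C}\cap(g_0+\mathfrak J_m)$. ∎

## 6. Proofs of Theorems A and B

We now need one deformation that obstructs all torsion subrepresentations simultaneously. We start with a lemma in commutative algebra.

**Lemma 6.1.** *Let $k$ be finite. Let $(R,\mathfrak r)$ be a complete noetherian local $k$-algebra with residue field $k$, which is a domain but not a field. A faithful profinite $R$-module $\mathbb E$ contains an element with zero annihilator.*

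*Proof.* Suppose that every element is torsion. The sets $\{y:\operatorname{Ann}(y)\not\subset\mathfrak r^t\}$ are closed and cover $\mathbb E$. By Baire's theorem, one of them contains a coset of an open submodule $\mathbb E_0$. Every element of $\mathbb E_0$ is then killed by an element of the compact set
$$\mathcal S=(R\smallsetminus\mathfrak r^t)\cdot(R\smallsetminus\mathfrak r^t)\subset R\smallsetminus\{0\}.$$

Fix $0\ne x\in\mathfrak r$. We claim that for each finitely generated submodule $M=\sum_{j=1}^nRy_j$ of $\mathbb E_0$, there is $s\in\mathcal S$ with $s^2M[1/x]=0$.

By primary decomposition, $M[1/x]$ embeds in a finite product of modules $M_i=M\otimes B_i$, where $B_i=R_{\mathfrak p_i}/\mathfrak p_i^{a}R_{\mathfrak p_i}$ and $x\notin\mathfrak p_i$. Extend $x$ to a system of parameters of $R/\mathfrak p_i$. This shows that $B_i$ is finite-dimensional over a subfield $k_i\supset k(x)$.

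For $u\in k_i^n$, consider the $k_i$-linear map $B_i\to M_i$ given by $b\mapsto b\sum u_jy_j$. Since $k[x]$ is infinite, we can choose $u\in k[x]^n$ so that this map has maximal rank for every $i$. Put $y=\sum u_jy_j$.

In a linear space of linear maps over an infinite field, every member sends the kernel of a member of maximal rank into the image of that member. So $\operatorname{Ann}_R(y)M_i\subset B_iy$. If $s\in\mathcal S$ kills $y$, then $s^2$ kills every $M_i$. This proves the claim.

By compactness of $\mathcal S$, a single $s$ works for all $M$. Every element of the profinite module $s^2\mathbb E_0$ is then killed by a power of $x$. By Baire's theorem again, one power of $x$ kills an open submodule. Finite $R$-modules are also killed by powers of $x$. So some $s^2x^b$ kills $\mathbb E$, a contradiction. ∎

From now on $k,\Omega,S$ are as in Fact 2.3. Each $\Omega[\mathfrak m_S^n]$ has finite length, and its constituents are among those of $\Omega[\mathfrak m_S]$. In particular, finitely generated subrepresentations of $\Omega$ have finite length and $\mathrm{GK}\le d$.

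Let $\mathbf I$ be an injective envelope, among smooth representations of $G$, of the direct sum of the constituents of $\Omega[\mathfrak m_S]$. Put $Y^\natural=\operatorname{Hom}_G(Y,\mathbf I)$. This functor is exact, and it is faithful on subquotients of $\Omega$. The $S$-module $\Omega^\natural$ is profinite, and $\Omega^\natural/\mathfrak m_S\Omega^\natural=\Omega[\mathfrak m_S]^\natural$ is finite. By Nakayama's lemma, $\Omega^\natural$ is finitely generated over $S$.

**Lemma 6.2.** *If $Y\subset\Omega$ is a torsion subrepresentation, then so is $SY$.*

*Proof.* Let $f_1,\dots,f_n$ generate $\Omega^\natural$, and let $\mathbf f=\sum f_j:\Omega^n\to\mathbf I$. Subrepresentations of $\Omega^n$ satisfy the descending chain condition. So there are $s_1,\dots,s_m\in S$ with $\bigcap_i\ker(\mathbf fs_i)\subset\ker(\mathbf fs)$ for all $s\in S$.

Fix $s$. By injectivity of $\mathbf I$, we can write $\mathbf fs=\sum_i\theta_i\mathbf fs_i$ with $\theta_i\in\operatorname{End}_G(\mathbf I)$. Since $S$ is commutative and the $f_j$ generate, $fs=\sum_i\theta_ifs_i$ for every $f\in\Omega^\natural$. Thus any $f$ killing $\sum s_iY$ also kills $sY$. It follows that $SY=\sum_{i=1}^ms_iY$, which is torsion. ∎

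For an irreducible $\pi\subset\Omega$, let $\mathcal T(\pi)$ be the union of the subgroups $\mathcal E(\pi,\Omega\to\Omega/Y)$ over all torsion subrepresentations $Y\subset\Omega$. The union is directed, so $\mathcal T(\pi)$ is a subgroup of $\operatorname{Hom}_I(\pi,\Omega)$.

**Proposition 6.3.** *The subgroup $\mathcal T(\pi)$ has infinite index.*

*Proof.* Let $\mathfrak q$ be maximal among the associated primes of $\Omega^\natural$, and put $R=S/\mathfrak q$. Then $(\Omega/\mathfrak q\Omega)^\natural=\Omega^\natural[\mathfrak q]$ is nonzero and torsion-free over $R$.

Among the nonzero quotients $Q$ of $\Omega/\mathfrak q\Omega$ by $S$-stable subrepresentations, choose one with $\operatorname{rank}_RQ^\natural$ minimal. Let $f:\Omega\to Q$ be the projection. Then:

* $R$ is not a field. Otherwise $Q$ would have finite length, hence $\mathrm{GK}(Q)\le d$, whereas $\operatorname{rk}_KQ>0$.
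* Every nonzero $s\in R$ is surjective on $Q$, because $(Q/sQ)^\natural=Q^\natural[s]=0$.
* Every proper $S$-stable subrepresentation $Q'\subset Q$ is killed by a nonzero element of $R$. Indeed, by minimality $Q'^\natural=Q^\natural/(Q/Q')^\natural$ is a finitely generated torsion $R$-module.

Put $\mathbb E=\operatorname{Hom}_I(\pi,\Omega)/\mathcal E(\pi,f)$. The Hom spaces in the definition of $\mathcal E(\pi,f)$ are profinite, so $\mathbb E$ is a profinite $R$-module. It is faithful, by Proposition 5.1 applied to the surjections $sf$ for $0\ne s\in R$. By Lemma 6.1, the torsion submodule of $\mathbb E$ has infinite index.

Let $\varepsilon\in\mathcal E(\pi,\Omega\to\Omega/Y)$ with $Y$ torsion. By Lemma 6.2, $f(SY)$ is torsion, so it is a proper subrepresentation of $Q$. It is therefore killed by some $0\neq s\in R$. Then $sf$ factors through $\Omega/Y$, so $s\varepsilon\in\mathcal E(\pi,f)$. Thus $\mathcal T(\pi)$ maps into the torsion submodule of $\mathbb E$. ∎

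### Proof of Theorem B

Take an irreducible $\pi\subset\Omega$ and $\varepsilon\in\operatorname{Hom}_I(\pi,\Omega)\smallsetminus\mathcal T(\pi)$. Twist $\pi\oplus\Omega$ by $g(v,y)=(v,y+\varepsilon v)$. The result is admissible, with subrepresentation $\Omega$ and quotient $\pi$. Let $\mathcal V$ be the subrepresentation generated by a vector outside $\Omega$, and put $Y=\mathcal V\cap\Omega$.

Since $\mathcal V$ surjects onto $\pi$, the space $\mathcal V/Y$ is the graph of a $K$-map $a:\pi\to\Omega/Y$. The space $g^{-1}\mathcal V/Y$ is stable under the untwisted action of $N$, and it is the graph of $a-\varepsilon$. So $a-\varepsilon$ is an $N$-map, and $\varepsilon\in\mathcal E(\pi,\Omega\to\Omega/Y)$.

By the choice of $\varepsilon$, the representation $Y$ is not torsion. Hence $\mathrm{GK}(Y)=\mathrm{GK}(\mathcal V)=3d$. Finitely generated subrepresentations of $\Omega$ have $\mathrm{GK}\le d$, so $Y$ is not finitely generated. In particular $\mathcal V$ has infinite length. ∎

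### Proof of Theorem A

Let $\mathcal W$ be the ring of Witt vectors of $k$, and let $E=\mathcal W[1/p]$.

**Lifting.** We lift $\Omega$ as in [Pa2]. The module $\Omega^\vee$ is projective over $k[[K]]$. It is also projective over $k[[N]]$, because $[N:I]=2$ is prime to $p$. Lift it to projective modules over $\mathcal W[[K]]$ and over $\mathcal W[[N]]$. By projectivity, their restrictions to $I$ are isomorphic by an isomorphism lifting the identity. Gluing and dualizing gives an admissible unitary Banach representation $\mathbf B$ of $G$, whose unit ball $\mathbf B^0$ reduces to $\Omega$.

For each $\varepsilon\in\operatorname{End}_I(\Omega)$ choose a lift $\tilde\varepsilon\in\operatorname{End}_I(\mathbf B^0)$, again by projectivity. Let $\mathbf B_\varepsilon$ be the twist of $\mathbf B$ by $g_\varepsilon=1+p\tilde\varepsilon$. Its reduction is still $\Omega$. A closed subrepresentation $\Pi\subset\mathbf B_\varepsilon$ has reduction $(\Pi\cap\mathbf B^0)/p\subset\Omega$.

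**Excluding torsion subrepresentations.** For an irreducible $\pi\subset\Omega$, let $\mathcal B(\pi)$ be the set of $\varepsilon$ such that $\mathbf B_\varepsilon$ has a closed subrepresentation whose reduction is torsion and contains $\pi$.

Suppose $\varepsilon,\varepsilon'\in\mathcal B(\pi)$, with subrepresentations $\Pi,\Pi'$ and reductions $Y,Y'$. Lift $v\in\pi$ to $x\in\Pi\cap\mathbf B^0$ and to $x'\in\Pi'\cap\mathbf B^0$. The classes
$$a(v)=\frac{x-x'}p,\qquad b(v)=\frac{g_\varepsilon^{-1}x-g_{\varepsilon'}^{-1}x'}p\qquad\text{in }\Omega/(Y+Y')$$
do not depend on the lifts. The map $a$ is $K$-equivariant. The map $b$ is $N$-equivariant, because $g_\varepsilon^{-1}\Pi$ and $g_{\varepsilon'}^{-1}\Pi'$ are stable under the untwisted action of $N$. Since $a-b=\varepsilon-\varepsilon'$, we conclude that $(\varepsilon-\varepsilon')|_\pi\in\mathcal T(\pi)$.

The restriction map $\operatorname{End}_I(\Omega)\to\operatorname{Hom}_I(\pi,\Omega)$ is surjective. By Proposition 6.3, $\mathcal B(\pi)$ therefore lies in a coset of a subgroup of infinite index. There are finitely many $\pi$, since each is generated by an element of the finite set $\Omega^{K_1}$. By B. H. Neumann's lemma, finitely many cosets of subgroups of infinite index cannot cover a group. Choose $\varepsilon$ outside all the $\mathcal B(\pi)$. Then every nonzero closed subrepresentation of $\mathbf B_\varepsilon$ has positive rank.

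**Absolute irreducibility.** For a finite extension $E'/E$, every nonzero closed subrepresentation of $\mathbf B_\varepsilon\otimes E'$ also has positive rank. Indeed, as an $E$-representation it has a nonzero map to $\mathbf B_\varepsilon$, whose image is closed by admissibility.

Among all such $E'$ and all such subrepresentations $\Pi$, choose one of minimal rank over $E'$. By the descending chain condition we may take $\Pi$ irreducible. For a finite Galois extension $E''/E'$, the representation $\Pi\otimes E''$ is the sum of the conjugates of an irreducible closed subrepresentation. It is therefore a direct sum of irreducible closed subrepresentations. By minimality of the rank there is only one summand. So $\Pi$ is absolutely irreducible.

**Conclusion.** Since $\Pi$ has positive rank, $\mathrm{GK}(\Pi)=3d$. Its reduction is a subrepresentation of positive rank of a scalar extension of $\Omega$, so it has infinite length. If its locally analytic vectors had an infinitesimal character, then $\mathrm{GK}(\Pi)<2d$ by [DPS1, Theorem 1.5]. So they have none. ∎

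## References

[AB] K. Ardakov, K. Brown, *Ring-theoretic properties of Iwasawa algebras: a survey*, Doc. Math., Extra Vol. (2006).

[Ar] K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012).

[AWZ] K. Ardakov, F. Wei, J. Zhang, *Reflexive ideals in Iwasawa algebras*, Adv. Math. 218 (2008).

[B1] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod p cohomology for GL₂*, Invent. Math. 234 (2023).

[B2] The same authors, *Conjectures and results on modular representations of GLₙ(K) for a p-adic field K*, Mem. Amer. Math. Soc. 315 (2025).

[B3] The same authors, *Finite length for unramified GL₂*, arXiv:2501.03644.

[Bj] J.-E. Björk, *The Auslander condition on Noetherian rings*, Lecture Notes in Math. 1404 (1989).

[BP] C. Breuil, V. Paškūnas, *Towards a modulo p Langlands correspondence for GL₂*, Mem. Amer. Math. Soc. 216 (2012).

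[CDP] P. Colmez, G. Dospinescu, V. Paškūnas, *The p-adic local Langlands correspondence for GL₂(Qₚ)*, Camb. J. Math. 2 (2014).

[DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for GL₂*, arXiv:2611.20896.

[Do] G. Dospinescu, *Actions infinitésimales dans la correspondance de Langlands locale p-adique*, Math. Ann. 354 (2012).

[DPS1] G. Dospinescu, V. Paškūnas, B. Schraen, *Gelfand–Kirillov dimension and the p-adic Jacquet–Langlands correspondence*, arXiv:2201.12922.

[DPS2] The same authors, *Infinitesimal characters in arithmetic families*, Selecta Math. 31 (2025).

[DS] G. Dospinescu, B. Schraen, *Endomorphism algebras of admissible p-adic representations of p-adic Lie groups*, Represent. Theory 17 (2013).

[Em] M. Emerton, *Ordinary parts of admissible representations of p-adic reductive groups I*, Astérisque 331 (2010).

[Ka] I. Kaplansky, *The Weierstrass theorem in fields with valuations*, Proc. Amer. Math. Soc. 1 (1950).

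[LS] D. Le, M. Singh, *On the existence of nonadmissible irreducible smooth representations of p-adic GLₙ*, arXiv:2611.05552.

[Ma] S. Marshall, *Bounds for the multiplicities of cohomological automorphic forms on GL₂*, Ann. of Math. 175 (2012).

[Pa1] V. Paškūnas, *Coefficient systems and supersingular representations of GL₂(F)*, Mém. Soc. Math. Fr. 99 (2004).

[Pa2] V. Paškūnas, *Admissible unitary completions of locally Qₚ-rational representations of GL₂(F)*, Represent. Theory 14 (2010).

[Sc] B. Schraen, *Sur la présentation des représentations supersingulières de GL₂(F)*, J. Reine Angew. Math. 704 (2015).

[So1] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.

[So2] R. Sorgdrager, *Gelfand–Kirillov dimensions and the p-adic Langlands program*, PhD thesis (2026).

[Wu] Z. Wu, *A note on presentations of supersingular representations of GL₂(F)*, Manuscripta Math. (2021).

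[Zh] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
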